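\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\newcommand{\Fr}{\mathrm{Fr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
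\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Dihedral capitulation of genus one curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve of analytic rank at most one, and let $n$ be an odd integer such that $E$ has no rational isogeny of prime degree dividing $n$. We prove that every genus one curve representing an element of order $n$ in $\Sha(E/\Q)$ has a point over a dihedral field of degree $n$. This degree is the least possible. The same holds in any rank if the primes dividing $n$ are good, ordinary and at least $5$. We deduce the existence of solvable points of minimal degree, and an analogue for $\Sha$ of the principal ideal theorem.

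Given a zero-free half-plane for Dedekind zeta functions, we also bound the discriminant of the dihedral field. For $n=5$, and almost all $E$ with good ordinary reduction at $5$, the bound is $H_E^{o(1)}$, where the geometry of numbers gives $O(H_E^{8})$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/\Q$ be an elliptic curve of conductor $N$. An element of the Tate--Shafarevich group $\Sha(E/\Q)$ is represented by a genus one curve $C$, with Jacobian $E$, that has points over all completions of $\Q$. Following Radi\v{c}evi\'c \cite{Rad}, we say that the element \emph{capitulates} over a number field $F$ if $C(F)\neq\emptyset$.

If the element has order $n$, then $n$ divides the degree of any such $F$. Cassels \cite{Cas} proved that degree $n$ is attained: for $n\geq3$ the curve embeds in $\PP^{n-1}$ with degree $n$, and one cuts it with a hyperplane. For odd $n$, Radi\v{c}evi\'c used Minkowski's theorem to choose the hyperplane so that
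\begin{equation}\label{eq:mink}
|\disc F|\leq c(n)H_E^{2n-2},\qquad H_E=\max(|c_4|^{1/4},|c_6|^{1/6}),
\end{equation}
where $c_4$ and $c_6$ belong to a minimal equation for $E$. An earlier bound, for fixed $E$ and varying $n$, is due to Hriljac \cite{Hr}.

The classical capitulation theorems also control the Galois group. The ideal classes of a number field become principal in an abelian extension whose Galois group is the class group. By the theorem of Albert, Brauer, Hasse and Noether, a Brauer class of order $n$ over a number field is split by a cyclic extension of degree $n$. A general hyperplane section of $C$, in contrast, has Galois group $S_n$. \c{C}iperiani and Wiles \cite{CW} proved that $C$ has a point over some solvable extension when $E$ is semistable, but their theorem does not control the degree.

We show that one can have the least degree and a solvable Galois group together. Call a field $F$ of odd degree $n$ \emph{dihedral with resolvent $K$} if $K$ is a quadratic field and $FK/\Q$ is Galois with dihedral group of order $2n$. Then $FK/K$ is cyclic of degree $n$.

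\begin{example}
Selmer's curve $3x^3+4y^3+5z^3=0$ has the point $(-\sqrt[3]{36}:3:0)$, defined over a dihedral field with resolvent $\Q(\sqrt{-3})$. Solvability is automatic here because $S_3$ is solvable. The problem begins with curves of degree $5$ in $\PP^4$.
\end{example}

\begin{theorem}\label{thm:main}
Let $n\geq3$ be odd, and suppose that $E$ has no rational $p$-isogeny for any prime $p\mid n$. Suppose also that one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item The analytic rank of $E$ is at most one.
\item Every prime $p\mid n$ is at least $5$ and is of good ordinary reduction for $E$.
\end{enumerate}
Then there is an imaginary quadratic field $K$ such that every element of order $n$ in $\Sha(E/\Q)$ capitulates over infinitely many dihedral fields of degree $n$ with resolvent $K$.
\end{theorem}

In case (a) nothing is assumed about the reduction of $E$ at any prime. In neither case is there a condition on Tamagawa numbers. The theorem has two consequences.

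\begin{corollary}\label{cor:solv}
Suppose that $E$ has analytic rank at most one and no rational isogeny of prime degree $p\geq5$. Then every element of $\Sha(E/\Q)$, of any order $n$, capitulates over a field of degree exactly $n$ with solvable Galois closure.
\end{corollary}

\begin{corollary}[A principal ideal theorem]\label{cor:pit}
Let $E$ and $n$ be as in Theorem \ref{thm:main}, and let $S$ be a subgroup of $\Sha(E/\Q)[n]$. There are an imaginary quadratic field $K$ and a field $F$ of degree $|S|$ such that $FK/K$ is abelian with group isomorphic to $S$, and every element of $S$ capitulates over $F$.
\end{corollary}

Our second theorem bounds the discriminant. A \emph{Heegner field} for $(E,n)$ is an imaginary quadratic field $K$, of discriminant $D<-4$ prime to $n$, in which every prime dividing $N$ splits. The bound involves an invariant $\mu_p\in\{1,2,\dots,\infty\}$ that measures the divisibility by $p$ of Kolyvagin's derived Heegner points (Definition \ref{def:mu}). Kolyvagin conjectured that $\mu_p$ is finite; the cases we use, and bounds for $\mu_p$, are recalled in Theorem \ref{thm:known}. We also need the following statement.
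\begin{itemize}
\item[(Z)] There is a constant $\theta<1$ such that no Dedekind zeta function has a zero with real part greater than $\theta$.
\end{itemize}
It follows from the generalised Riemann hypothesis. An unconditional proof has been announced by Cureton and Thorner, building on work of OpenAI \cite{OAq}; see \cite{FSW} and \cite{Liu}. Since that work is very recent we keep (Z) as a visible hypothesis, and allow constants to depend on $\theta$. It is not used in the three results above.

\begin{theorem}\label{thm:bound}
Assume \textup{(Z)}. Let $n\geq3$ be odd, suppose that $E$ has no rational $p$-isogeny for $p\mid n$, and let $K$ be a Heegner field for which $\mu=\max_{p\mid n}\mu_p$ is finite. Put $r=\max_{p\mid n}\dim\Sel^{(p)}(E/K)$, and let $\omega(N)$ be the number of primes dividing $N$. Then every element of order $n$ in $\Sha(E/\Q)$ capitulates over a dihedral field $F$ of degree $n$ with
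\[
\log|\disc F|\leq c(n)\,\mu r\,\bigl(\mu r+\omega(N)+\log|D|+\log\log N\bigr).
\]
\end{theorem}

The height of $E$ does not appear. When $n$, $\mu$ and $r$ are bounded, $|\disc F|$ is at most a fixed power of $2^{\omega(N)}|D|\log N$.

\begin{corollary}\label{cor:five}
Assume \textup{(Z)}, and order elliptic curves over $\Q$ by height. For all $E$ with good ordinary reduction at $5$, outside a set of density zero, every element of order $5$ in $\Sha(E/\Q)$ capitulates over a dihedral quintic field $F$ with
\[
|\disc F|\leq\exp\bigl(c\,(\log\log H_E)^{10}\bigr).
\]
\end{corollary}

\begin{remark}
Hypotheses (a) and (b) serve only to supply a Heegner field with every $\mu_p$ finite. We have not been able to remove the condition on isogenies. Theorem \ref{thm:bound} does not improve on \eqref{eq:mink} for every curve, because good uniform bounds for $r$ and $\mu$ are not known. Corollary \ref{cor:five} concerns $n=5$ because it uses the average size of the $5$-Selmer group \cite{BS}. A positive proportion of curves is expected to have $\Sha(E/\Q)[5]\neq0$, but we do not prove this.
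\end{remark}

\subsection{Twisting by a cyclic extension}
Let $n=p^k$, and lift the given element to a class $c$ in the $n$-Selmer group. For a cyclic extension $L/K$ of degree $n$, let $A$ be the kernel of the trace $\Res_{L/K}E\to E$. It contains $E[n]$. As in the work of Mazur and Rubin \cite{MR2}, the Selmer group of $A$ is controlled by a Selmer group for $E[p]$ whose local conditions have been changed at the primes that ramify in $L$. We choose those primes so that only the multiples of $c$ survive. If $A(K)$ has rank at least $n-1$, then $\Sha(A/K)$ has no $p$-torsion, and $c$ capitulates over $L$.

\subsection{Non-vanishing of Heegner points}
The main difficulty is to show that $A(K)$ has this rank. The characters involved have fixed order and are subject to many conditions, and $E$ may have additive reduction at $p$. We construct many blocks of primes such that the union of any odd number of blocks is a suitable ramification set. A derived Heegner point, viewed as a function of the set of blocks chosen, is congruent to a polynomial of low degree. It is non-zero at the empty set because $\mu_p$ is finite, and so it cannot vanish at all the odd sets.

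Congruences of this kind were used by Kriz and Nordentoft \cite{KN} for cyclotomic twists of fixed order, and for quadratic twists in OpenAI's work on the $2$-converse theorem \cite{OAg}, \cite{BT}. The use of tame ring class characters that are trivial at $p$, to avoid hypotheses on the reduction, appears in \cite{OAs}, \cite{BT2}. Our treatment of the derived classes adapts \cite{Gr}, \cite{McC}, \cite{MR1} and \cite{Ho}. The idea of reaching elements of $\Sha$ through such classes goes back to Kolyvagin; see \cite{Ko}, \cite{McC}, \cite{CW} and \cite{CS}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} collects the Galois cohomology and class field theory we need. Section \ref{sec:classes} constructs twisted Kolyvagin classes and shows how their non-vanishing spreads from one set of primes to another. Section \ref{sec:blocks} constructs the blocks and proves the non-vanishing theorem. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:cap}, and the discriminant bounds in Section \ref{sec:bound}.

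\section{Preliminaries}\label{sec:prelim}

Until Section \ref{sec:proofs} we fix an odd prime $p$ such that $E[p]$ is irreducible, a power $n=p^k$, and a Heegner field $K$ for $(E,n)$. Let $\tau$ be complex conjugation, and denote its eigenspaces by superscripts $\pm$. Let $\Sigma$ be the set of primes of $K$ dividing $Np$.

\subsection{The Galois action on torsion points}

\begin{lemma}\label{lem:image}
\begin{enumerate}[label=(\roman*)]
\item $E[p]$ is an absolutely irreducible $G_K$-module, and $E(K')[p]=0$ for every abelian extension $K'/K$.
\item $H^1(\Gal(K(E[p^M])/K),E[p^M])=0$ for all $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $K$ is ramified at a prime not dividing $Np$, the groups $G_K$ and $G_\Q$ have the same image in $\mathrm{Aut}\,E[p^M]$. The eigenvalues of $\tau$ on $E[p]$ are distinct and rational, so irreducibility implies absolute irreducibility. If $E(K')[p]\ne0$, then $E(K')[p]=E[p]$ and $G_K$ acts through an abelian group, which is impossible. This proves (i).

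Let $\bar G$ be the image in $\mathrm{GL}_2(\F_p)$. We claim that it contains a scalar other than $1$, and use the classification in \cite[\S2]{Se1}. If $p$ divides $|\bar G|$, then $\bar G\supset\mathrm{SL}_2(\F_p)$. Suppose that $p\nmid|\bar G|$ and that the claim fails. Then $\bar G$ embeds in $\mathrm{PGL}_2(\F_p)$, so it is dihedral or is one of $A_4$, $S_4$, $A_5$. Every Klein four-group in $\mathrm{GL}_2(\F_p)$ contains $-1$, so $\bar G$ is dihedral of order $2m$ with $m\geq3$ odd. As the determinant is onto, $p=3$. But then $|\bar G|$ divides $16$, a contradiction.

If $g\in G_K$ acts on $E[p]$ as a scalar $a\ne1$, then $g^{p^{M-1}}$ acts on $E[p^M]$ as a scalar congruent to $a$ modulo $p$. Sah's lemma gives (ii).
\end{proof}

By (i) we may identify $H^1(K,E[p^j])$ with the $p^j$-torsion of $H^1(K,E[p^M])$ for $j\leq M$.

\subsection{Kolyvagin primes and Selmer groups}
Put $a_\ell=\ell+1-\#\tilde E(\F_\ell)$. Let $\cP_M$ be the set of primes $\ell\nmid Np$ that are inert in $K$ and satisfy $\ell+1\equiv a_\ell\equiv0\pmod{p^M}$. For such $\ell$, let $K_\ell$ be the completion of $K$ at $\ell$, and let $\loc_\ell$ denote restriction to $K_\ell$. Frobenius at $\ell$ acts on $E[p^M]$ as an involution with cyclic eigenspaces, so $E[p^M]\subset E(K_\ell)$.

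For a finite set $Q\subset\cP_1$, let $K[Q]$ be the ring class field of conductor $\prod_{\ell\in Q}\ell$, and put $\cG_Q=\Gal(K[Q]/K)$. We recall the following from \cite[\S3]{Gr}. The extension $K[Q]/K$ is unramified outside $Q$, and $\tau$ acts on $\cG_Q$ by inversion. The group $\Gal(K[Q]/K[\emptyset])$ is the direct product of the inertia groups $G_\ell$ for $\ell\in Q$. Each $G_\ell$ is cyclic of order $\ell+1$, and we fix a generator $\sigma_\ell$. An inert prime outside $Q$ splits completely in $K[Q]/K$. Hence for $\ell\in Q$ the completion $K'_\ell$ of $K[Q]$ above $\ell$ is independent of $Q$, and is totally ramified over $K_\ell$ with group $G_\ell$.

A local class is \emph{transverse} if it becomes trivial over $K'_\ell$. The group $H^1(K_\ell,E[p])=\Hom(G_{K_\ell},E[p])$ is the direct sum of its unramified and transverse subgroups. Each of these has one-dimensional eigenspaces for $\tau$. Each is isotropic for the Tate pairing $\langle\ ,\ \rangle_\ell$, because a character of odd order has cup square zero. The pairing is symmetric, perfect and $\tau$-invariant. So $H^1(K_\ell,E[p])^\pm$ is a hyperbolic plane, and its only two isotropic lines are the unramified line and the transverse line.

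Let $\cS(Q)\subset H^1(K,E[p])$ be the group of classes that are transverse at the primes in $Q$ and lie in the local Kummer image at all other places. Thus $\cS(\emptyset)=\Sel^{(p)}(E/K)$. We write $\sd$ for symmetric difference, and abbreviate $\{\ell\}$ to $\ell$.

\begin{lemma}\label{lem:switch}
Let $\ell\in\cP_1$ and let $\epsilon$ be a sign. Then $\loc_\ell$ is non-zero on exactly one of $\cS(Q)^\epsilon$ and $\cS(Q\sd\ell)^\epsilon$. Its kernel there is the other group, and has codimension one. In particular the parity of $\dim\cS(Q)$ is independent of $Q$.
\end{lemma}

\begin{proof}
Let $V$ be the group of classes of sign $\epsilon$ that satisfy the local conditions of $\cS(Q)$ away from $\ell$. These conditions are self-dual. By Poitou--Tate duality \cite[Theorem 2.3.4]{MR1}, the image of $V$ in $H^1(K_\ell,E[p])^\epsilon$ is its own orthogonal complement. It is therefore the unramified line or the transverse line.
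\end{proof}

\subsection{Special primes}
Let $U\subset K^\times/K^{\times n}$ be the finite group of classes whose valuations outside $\Sigma$ are divisible by $n$. For $M\geq k$ put $\Omega_0=K(E[p^M],U^{1/n})$, a Galois extension of $\Q$. A prime $\ell\in\cP_M$ is \emph{special of level $M$} if the prime of $K$ above it splits completely in $\Omega_0$.

\begin{lemma}\label{lem:cheb}
Let $X\subset H^1(K,E[p^M])$ be a finite $\tau$-stable subgroup, and let $\phi:X\to E[p^M]$ be a $\tau$-equivariant homomorphism. There are infinitely many special primes $\ell$ of level $M$ such that every $x\in X$ is unramified at $\ell$ and satisfies
\[
x(\Fr_\ell^2)=\phi(x).
\]
Here $\Fr_\ell\in G_\Q$ is a Frobenius element at $\ell$ that acts on $E[p^M]$ as $\tau$.
\end{lemma}

\begin{proof}
By Kummer theory $G_K$ acts on $\Gal(\Omega_0/K(E[p^M]))$ by scalars, so there is no non-zero equivariant map from this group to $E[p^M]$. With Lemma \ref{lem:image}(ii), this gives $H^1(\Gal(\Omega_0/K),E[p^M])=0$. So $X$ injects into $\Hom(G_{\Omega_0},E[p^M])$.

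The image of the evaluation map $G_{\Omega_0}\to\Hom(X,E[p^M])$ is a $G_K$-submodule. By absolute irreducibility and Nakayama's lemma, $G_K$ spans $\mathrm{End}\,E[p^M]$. Every submodule therefore has the form $\Hom(X/X',E[p^M])$, and the injectivity just proved forces $X'=0$. So the evaluation map is onto. Let $\Omega_X$ be the fixed field of its kernel, which is Galois over $\Q$.

Choose $h\in G_{\Omega_0}$ with $x(h)=\frac12\phi(x)$ for all $x\in X$. Let $\ell\nmid NDp$ be unramified in $\Omega_X$ with Frobenius $\tau h$. Then $\ell$ is special, and
\[
x\bigl((\tau h)^2\bigr)=\tau\bigl((\tau x)(h)\bigr)+x(h)=\phi(x).\qedhere
\]
\end{proof}

The next lemma is a ring class version of a criterion of Gras and Munnier \cite{GM}.

\begin{lemma}\label{lem:char}
If $\ell$ is special, there is a character $\psi_\ell:\cG_\ell\to\Z/n$ that is surjective on $G_\ell$ and trivial on the decomposition groups of the primes in $\Sigma$.
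\end{lemma}

\begin{proof}
Let $\Gamma$ be the quotient of $\cG_\ell$ by those decomposition groups and by $n$th powers. The Artin map on principal ideals identifies $G_\ell$ with $\F_{\ell^2}^\times/\F_\ell^\times$. Suppose that $a\in K^\times$ is prime to $\ell$ and that the ideal $(a)$ is trivial in $\Gamma$. Then $(a)=\mathfrak b^n\mathfrak s\,(a')$, where $\mathfrak s$ is supported on $\Sigma$ and $a'$ reduces into $\F_\ell^\times$. So $a/a'\in U$, and $a/a'$ is an $n$th power in $K_\ell$. It follows that $G_\ell/G_\ell^n\cong\Z/n$ injects into $\Gamma$. Since $n$ kills $\Gamma$, the image is a direct summand.
\end{proof}

\section{Twisted Kolyvagin classes}\label{sec:classes}

\subsection{Heegner points}
Fix a modular parametrisation $X_0(N)\to E$ of least degree taking $\infty$ to $0$, and let $y_Q\in E(K[Q])$ be the Heegner points of \cite[\S3]{Gr}. Put $N_\ell=\sum_{g\in G_\ell}g$. We use three properties \cite[Proposition 3.7, and the proof of Proposition 6.2(1)]{Gr}.
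\begin{enumerate}[label=(H\arabic*)]
\item $N_\ell\,y_Q=a_\ell\,y_{Q\setminus\ell}$ for $\ell\in Q$.
\item Modulo any prime above $\ell\in Q$, the point $y_Q$ is the image of $y_{Q\setminus\ell}$ under the Frobenius endomorphism $\Fr$ of $\tilde E/\F_\ell$.
\item At any prime above $N$, the point $y_Q$ lies in the identity component $E^0$ of the N\'eron model, up to a point of $E(\Q)_{\rm tors}$.
\end{enumerate}
Note that $E(\Q)_{\rm tors}$ has order prime to $p$.

\subsection{Construction of the classes}
Let $\zeta$ be a primitive $n$th root of unity, and let $\cO=\Z_{(p)}[\zeta]$. This is a discrete valuation ring with uniformiser $\pi=\zeta-1$ and residue field $\F_p$. Fix a level $M\geq1$. An \emph{admissible character} is a character $\chi:\cG_{Q_\chi}\to\langle\zeta\rangle$, where $Q_\chi\subset\cP_{M+1}$ is finite, such that $\chi(\sigma_\ell)\neq1$ for all $\ell\in Q_\chi$, and $\chi$ is trivial on the decomposition groups at $\Sigma$. The trivial character is admissible, with $Q_\chi=\emptyset$. In this section $\chi$ is admissible and $Q$ ranges over the finite sets with $Q_\chi\subset Q\subset\cP_M$.

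Let $G_K$ act on $E(\bar K)\otimes\cO$ by $g*P=\chi(g)\,gP$, where $gP$ denotes the action on the first factor. Let $W_\chi=E[p^M]\otimes\cO$ be the $p^M$-torsion of this module. Define $\cS_\chi(Q)\subset H^1(K,W_\chi)$ by the following conditions. A class must lie in the image of $E(K_v)/p^M\otimes\cO$ for $v\in\Sigma$, be transverse at the primes in $Q$, and be unramified elsewhere.

The map $P\mapsto P\otimes(p/\pi)$ identifies $E[p]$ with $W_\chi[\pi]$. All composition factors of $W_\chi$ are $E[p]$, so $H^1(K,E[p])=H^1(K,W_\chi)[\pi]$. Under this identification
\begin{equation}\label{eq:socle}
\cS_\chi(Q)[\pi]\subset\cS(Q).
\end{equation}
To check this at $v\in\Sigma$, note that $p/\pi$ is part of a $\Z_{(p)}$-basis of $\cO$, so that $x\mapsto x\otimes(p/\pi)$ is injective on $H^1(K_v,E)[p]$. At $\ell\in Q$ it holds because $G_{K'_\ell}$ acts trivially on $W_\chi$. At the other primes it holds because inertia acts trivially.

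Put $[i]_x=1+x+\dots+x^{i-1}$ and $D_\ell(x)=\sum_{i=1}^{\ell}[i]_x\,\sigma_\ell^i$. Then $D_\ell(1)$ is Kolyvagin's derivative operator, and
\begin{equation}\label{eq:D}
(x\sigma_\ell-1)D_\ell(x)=[\ell+1]_x-N_\ell,\qquad
\sum_{i=0}^{\ell}x^i\sigma_\ell^i=N_\ell+(x-1)D_\ell(x).
\end{equation}
Write $x_\ell=\chi(\sigma_\ell)$. Then $[\ell+1]_{x_\ell}$ equals $\ell+1$ if $x_\ell=1$, and $0$ otherwise. Choose a set $T\subset\cG_Q$ of representatives for $\cG_\emptyset$, and define
\[
Z_\chi(Q)=\sum_{g\in T}\chi(g)\,g\prod_{\ell\in Q}D_\ell(x_\ell)\,y_Q\ \in\ E(K[Q])\otimes\cO.
\]
The module $E(K[Q])\otimes\cO$ is free over $\cO$, by Lemma \ref{lem:image}(i). Let $\cH$ be the submodule generated by the conjugates of the points $y_{Q'}$ with $Q'\subset Q$. By \eqref{eq:D} and (H1), the element $\prod D_\ell(x_\ell)y_Q$ is fixed modulo $p^M\cH$ by the twisted action of every $\sigma_\ell$. So modulo $p^M\cH$ the element $Z=Z_\chi(Q)$ is independent of $T$ and is fixed by the twisted action of $G_K$.

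Choose $Z'\in E(\bar K)\otimes\cO$ with $p^MZ'=Z$. Let $\kappa_\chi(Q)\in H^1(K,W_\chi)$ be the class of the cocycle
\begin{equation}\label{eq:cocycle}
g\longmapsto(g*Z'-Z')-\frac{g*Z-Z}{p^M},
\end{equation}
where the division takes place in $\cH$. Its restriction to $K[Q]$ is the Kummer class of $Z$. Thus $\kappa_\chi(Q)=0$ if and only if $Z$ is divisible by $p^M$ in $E(K[Q])\otimes\cO$.

\begin{proposition}\label{prop:classes}
\begin{enumerate}[label=(\roman*)]
\item $\kappa_\chi(Q)\in\cS_\chi(Q)$.
\item For $\ell\in\cP_M\setminus Q$, we have $\loc_\ell\kappa_\chi(Q)=0$ if and only if $\loc_\ell\kappa_\chi(Q\cup\ell)=0$.
\item If $\kappa_\chi(Q_\chi)\neq0$, then $y_\chi=\sum_{g\in\cG_{Q_\chi}}\chi(g)\,g\,y_{Q_\chi}$ is non-zero in $E(K[Q_\chi])\otimes\cO$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) At a prime outside $Q\cup\Sigma$, the extension $K[Q]/K$ is unramified and so are all Kummer classes. Let $v\in\Sigma$. The image of $\kappa_\chi(Q)$ in $H^1(K_v,E)\otimes\cO$ is given by the second term of \eqref{eq:cocycle}. By (H3) this is a cocycle on $\Gal(K_v^{\rm ur}/K_v)$ with values in $E^0(K_v^{\rm ur})\otimes\cO$. It is a coboundary by Lang's theorem \cite[I.3.8]{Mi}.

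Let $\ell\in Q$. Over $K'_\ell$ our class is the Kummer class of $Z$, so we must show that the reduction of $Z$ is divisible by $p^M$ in $\tilde E(\F_{\ell^2})\otimes\cO$. Since $\sigma_\ell$ acts trivially on reductions, $D_\ell(x_\ell)$ acts on them as $\sum_i[i]_{x_\ell}$. This is $\ell(\ell+1)/2$ if $x_\ell=1$, and $(\ell+1)/(1-x_\ell)$ otherwise. Both are divisible by $p^M$, because in the second case $\ell\in\cP_{M+1}$.

(ii) Let $\tilde Z\in\tilde E(\F_{\ell^2})\otimes\cO$ be the reduction of $Z_\chi(Q)$ at a prime above $\ell$. As $\ell$ splits completely in $K[Q]/K$, we have $\loc_\ell\kappa_\chi(Q)=0$ if and only if $\tilde Z$ is divisible by $p^M$.

By (i), $\loc_\ell\kappa_\chi(Q\cup\ell)$ is a homomorphism $G_\ell\to W_\chi$. Evaluate its cocycle on an element of inertia lifting $\sigma_\ell$, and reduce; reduction is injective on $W_\chi$. The first term of \eqref{eq:cocycle} reduces to zero. By \eqref{eq:D}, (H1) and (H2), the value is
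\[
\frac{a_\ell-(\ell+1)\Fr}{p^M}\,\tilde Z.
\]
The $p$-primary part of $\tilde E(\F_{\ell^2})$ is the sum of the eigenspaces $\Fr=\pm1$. These are cyclic, and their orders are the $p$-parts of $\ell+1\mp a_\ell$. On them the operator is multiplication by $\mp(\ell+1\mp a_\ell)/p^M$. Its kernel is therefore the subgroup of multiples of $p^M$, and this remains true after tensoring with $\cO$.

(iii) Expand $y_\chi$ using the second identity in \eqref{eq:D}, and divide by $\prod_{\ell\in Q_\chi}(x_\ell-1)$. One term is $Z_\chi(Q_\chi)$. By (H1), each of the others is an element of $\cH$ multiplied by at least one factor $a_\ell/(x_\ell-1)$, and these factors lie in $p^M\cO$. So $y_\chi=0$ implies $\kappa_\chi(Q_\chi)=0$.
\end{proof}

\subsection{Core sets}
Call $Q$ a \emph{core set} if $\dim\cS(Q)=1$. This does not depend on $\chi$ or $M$.

\begin{proposition}\label{prop:rigid}
Suppose that $\kappa_\chi(Q)\neq0$ for some $Q$. Then core sets exist, and $\kappa_\chi(Q')\neq0$ for every core set $Q'$ with $Q_\chi\subset Q'\subset\cP_M$.
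\end{proposition}

\begin{proof}
If $\ell\in\cP_M\setminus Q_\chi$, then $G_{K_\ell}$ acts trivially on $W_\chi$. So $H^1(K_\ell,E[p])$ injects into $H^1(K_\ell,W_\chi)$, a fact we use throughout.

We first move to a core set. By \eqref{eq:socle}, some multiple $x$ of $\kappa_\chi(Q)$ is a non-zero element of $\cS(Q)$. For each sign $\epsilon$ with $\cS(Q)^\epsilon\neq0$, pick a non-zero element of $\cS(Q)^\epsilon$, taking the component $x^\epsilon$ if that is non-zero. Lemma \ref{lem:cheb} gives a new prime $\ell\in\cP_M$ at which the chosen elements have non-zero localisation. Then $\loc_\ell\kappa_\chi(Q)\neq0$, so $\kappa_\chi(Q\cup\ell)\neq0$ by Proposition \ref{prop:classes}(ii). By Lemma \ref{lem:switch}, the dimensions $(a,b)$ of the two eigenspaces are replaced by $(|a-1|,|b-1|)$. Repeating this, we reach $(1,0)$, $(0,1)$ or $(0,0)$. The last is excluded because the class is non-zero. So we may assume that $Q$ is a core set.

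Suppose that a generator of $\cS(Q)$ has non-zero localisation at some $\ell\in\cP_M\setminus Q_\chi$. By Lemma \ref{lem:switch}, $Q\sd\ell$ is again a core set, and its generator has the opposite sign and non-zero localisation at $\ell$. Call the two sets \emph{adjacent}. By \eqref{eq:socle}, $\loc_\ell$ is injective on both $\cS_\chi(Q)$ and $\cS_\chi(Q\sd\ell)$. By Proposition \ref{prop:classes}(ii), $\kappa_\chi$ vanishes at both sets or at neither.

It remains to join two core sets $Q$ and $Q'$ by a chain of adjacent ones. We use induction on $|Q\sd Q'|$. Let $x$ generate $\cS(Q)$, with sign $\epsilon$. If $\loc_\ell x\neq0$ for some $\ell\in Q\sd Q'$, we replace $Q$ by $Q\sd\ell$ and are done.

Otherwise $x$ also generates $\cS(Q')$. Fix $\ell\in Q\sd Q'$, and let $w$ generate the one-dimensional space $\cS(Q\sd\ell)^{-\epsilon}$. Choose a new prime $q\in\cP_M$ at which both $x$ and $w$ have non-zero localisation. Then $Q\cup q$ is adjacent to $Q$, and $Q'\cup q$ is adjacent to $Q'$. Let $x'$ generate $\cS(Q\cup q)$. At $q$ the classes $x'$ and $w$ span the two different isotropic lines of sign $-\epsilon$, so $\langle x',w\rangle_q\ne0$. They satisfy the same local conditions away from $q$ and $\ell$. Global reciprocity gives $\langle x',w\rangle_\ell\neq0$, so $\loc_\ell x'\neq0$. The first case now applies to the pair $Q\cup q$, $Q'\cup q$.
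\end{proof}

\subsection{Kolyvagin's conjecture}
For the trivial character, $Z_1(Q)\in E(K[Q])$ is Kolyvagin's derived point. In particular $Z_1(\emptyset)$ is the basic Heegner point $y_K\in E(K)$.

\begin{definition}\label{def:mu}
Let $\mu_p$ be the least $M\geq1$ for which there is a finite set $Q\subset\cP_M$ with $Z_1(Q)\notin p^ME(K[Q])$. Put $\mu_p=\infty$ if there is no such $M$.
\end{definition}

\begin{theorem}\label{thm:known}
\begin{enumerate}[label=(\roman*)]
\item Suppose that $E$ has analytic rank at most one. For every odd $m$ there is a Heegner field for $(E,m)$ such that $y_K$ has infinite order. For any such field, $\mu_p\leq1+\ord_p[E(K):\Z y_K]<\infty$.
\item Suppose that $p\geq5$ is good ordinary and splits in $K$, and that $D$ is odd. Then $\mu_p<\infty$.
\item Suppose in (ii) that $G_\Q\to\mathrm{Aut}\,E[p]$ is onto. Then $\mu_p\leq1+\sum_{q\mid N}\ord_pc_q$, where the $c_q$ are the Tamagawa numbers of $E$.
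\end{enumerate}
\end{theorem}

\begin{proof}
For (i), the non-vanishing theorems of \cite{BFH} and \cite{FH} give a field $K$, in which all primes dividing $2Nm$ split, with $L'(E/K,1)\neq0$. Then $y_K$ has infinite order by \cite{GZ}, and finite index by Kolyvagin's theorem \cite[Theorem 1.3]{Gr}. Parts (ii) and (iii) are the first two theorems of the introduction of \cite{BCGS}, with the main conjectures they require supplied by \cite{BCS}.

In \cite{BCGS} the divisibility of $\kappa_1(Q)$ is measured in $H^1(K,E[p^M])$, so for (iii) we need that $\kappa_1(Q)$ is divisible by $p^j$ whenever $Z_1(Q)$ is, for $j\leq M$. In that case $\kappa_1(Q)$ comes from a class in $H^1(K,E[p^{M-j}])$ that is everywhere Kummer or transverse. This class lifts locally along $E[p^M]\to E[p^{M-j}]$. It lifts globally because $\Sha^2(K,E[p^j])$ is dual to $\Sha^1(K,E[p^j])$, which vanishes by Lemma \ref{lem:image}(ii).
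\end{proof}

\section{Blocks of primes}\label{sec:blocks}

In this section we assume that $\mu=\mu_p$ is finite, and put $M=k\mu$. By Proposition \ref{prop:rigid} and Lemma \ref{lem:switch}, the dimension $r$ of $\Sel^{(p)}(E/K)$ is odd. Fix an element $c$ of order $n$ in $\Sel^{(n)}(E/\Q)$. Regard it as a class in $H^1(K,E[n])^+$, and put $\bar c=p^{k-1}c\in\cS(\emptyset)^+$.

\subsection{Construction of the blocks}

\begin{proposition}\label{prop:blocks}
There is an integer $s$, with $1\leq s\leq r+1$, having the following property. For every $d\geq1$ there are disjoint sets $B_1,\dots,B_d$, each consisting of $s$ special primes of level $M+1$, such that
\begin{enumerate}[label=(\roman*)]
\item $\loc_\ell c=0$ for every $\ell$ in every $B_i$;
\item if $I\subset\{1,\dots,d\}$ has odd size and $Q_I=\bigcup_{i\in I}B_i$, then $\cS(Q_I)=\langle\bar c\rangle$.
\end{enumerate}
The primes may be chosen outside any given finite set.
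\end{proposition}

\begin{proof}
We choose the primes one at a time by Lemma \ref{lem:cheb}, always with $c\in X$ and $\phi(c)=0$. This ensures (i).

We begin with an auxiliary block $B_0$. For the set $Q$ of primes chosen so far, put $a=\dim\cS(Q)^+-1$ and $b=\dim\cS(Q)^-$. Choose the next prime so that localisation is non-zero on $\cS(Q)^+$ if $a>0$, and on $\cS(Q)^-$ if $b>0$. This requires at most two classes in $X$ besides $c$. By Lemma \ref{lem:switch}, $(a,b)$ is replaced by $(|a-1|,|b-1|)$. At the start $a+b=r-1$ is even. Let $s$ be the starting value of $\max(a,b)$, or $s=2$ if that is zero. After $s$ steps we have a set $B_0$ with $\cS(B_0)=\langle\bar c\rangle$.

Next we describe the other Selmer groups by a matrix. Fix a sign $\epsilon$. For each prime $\ell$ that has been chosen, including those in $B_0$, take a basis $e_\ell,e'_\ell$ of $H^1(K_\ell,E[p])^\epsilon$ as follows. The vector $e_\ell$ spans the local condition defining $\cS(B_0)^\epsilon$, the vector $e'_\ell$ spans the other isotropic line, and $\langle e_\ell,e'_\ell\rangle_\ell=1$. Since $\loc_\ell$ kills $\cS(B_0)$, Lemma \ref{lem:switch} gives a class $v_\ell\in\cS(B_0\sd\ell)^\epsilon$ with $\loc_\ell v_\ell=e'_\ell$. Define a matrix $\Theta$ by
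\[
\loc_{\ell'}v_\ell=\Theta_{\ell'\ell}\,e_{\ell'}\quad(\ell'\neq\ell),\qquad\Theta_{\ell\ell}=0.
\]
Global reciprocity, applied to $v_\ell$ and $v_{\ell'}$, shows that $\Theta$ is alternating.

Let $J$ be a set of chosen primes. A class of sign $\epsilon$ that satisfies the conditions of $\cS(B_0)$ outside $J$ is uniquely the sum of an element of $\cS(B_0)^\epsilon$ and a combination $\sum_{\ell\in J}\xi_\ell v_\ell$. It lies in $\cS(B_0\sd J)$ exactly when its $e_\ell$-coordinates vanish for all $\ell\in J$. Hence
\begin{equation}\label{eq:kernel}
\cS(B_0\sd J)^\epsilon/\cS(B_0)^\epsilon\cong\ker\Theta_J,
\end{equation}
where $\Theta_J$ is the principal submatrix indexed by $J$.

The classes $v_\ell$ of both signs are linearly independent modulo $\bar c$. So they generate, together with $c$, a direct sum of cyclic groups. When we choose a new prime $\ell'$, we may therefore prescribe the values $v_\ell(\Fr_{\ell'}^2)\in E[p]^\epsilon$ freely for both signs. Taking $e_{\ell'}$ to send $\Fr_{\ell'}^2$ to a fixed generator of $E[p]^\epsilon$, we see that the new row of $\Theta$ can be prescribed freely for both signs.

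Write $B_i=\{\ell_{i,1},\dots,\ell_{i,s}\}$. For $i\geq1$, choose $\ell'=\ell_{i,u}$ so that, for both signs, $\Theta_{\ell'\ell}=1$ if $\ell=\ell_{j,u}$ with $0\leq j<i$, and $\Theta_{\ell'\ell}=0$ for all other earlier primes $\ell$.

Let $|I|=m$ be odd and put $J=B_0\cup Q_I$, so that $B_0\sd J=Q_I$. Write an element of $\ker\Theta_J$ in blocks as $(\xi_0,\xi_1,\dots,\xi_m)$, with $\xi_i\in\F_p^s$. The equations are
\[
\Theta_{B_0}\xi_0=\sum_{j\geq1}\xi_j,\qquad
\sum_{j<i}\xi_j=\sum_{j>i}\xi_j\quad(1\leq i\leq m).
\]
Subtracting consecutive equations of the second kind gives $\xi_{i+1}=-\xi_i$ for $1\leq i<m$. As $m$ is odd, the equation for $i=1$ now gives $\xi_0=0$, and then the first equation gives $\xi_1=0$. So $\ker\Theta_J=0$, and (ii) follows from \eqref{eq:kernel}.
\end{proof}

\subsection{Polynomials on the cube}
The next lemma is a form of the principle, familiar from Smolensky's work \cite{Sm}, that a polynomial of low degree in odd characteristic cannot detect parity.

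\begin{lemma}\label{lem:cube}
Let $h\geq1$ and $d=2h-1$. Let $f$ be a function on the subsets of $\{1,\dots,d\}$ given by a finite sum
\[
f(I)=\sum_j\alpha_j\prod_{i\in I}z_{ij},\qquad\alpha_j\in\cO,\quad z_{ij}\in1+\pi\cO.
\]
If $f(\emptyset)\not\equiv0\pmod{\pi^h}$, then $f(I)\not\equiv0\pmod{\pi^h}$ for some $I$ of odd size.
\end{lemma}

\begin{proof}
Put $u_i=-1$ if $i\in I$ and $u_i=1$ otherwise. Then
\[
\prod_{i\in I}z_{ij}=\prod_{i=1}^d\Bigl(\frac{1+z_{ij}}2+\frac{1-z_{ij}}2\,u_i\Bigr).
\]
So $f=\sum_Jf_J\prod_{i\in J}u_i$, where $f_J$ is divisible by $\pi^{|J|}$. Suppose that $f$ vanishes modulo $\pi^h$ on all sets of odd size. Then $f\equiv u_1\cdots u_d\,f$ as functions. Since $2$ is a unit we may compare coefficients, and find $f_J\equiv f_{J^c}$. One of $J$ and its complement $J^c$ has at least $h$ elements. So every $f_J$ is divisible by $\pi^h$, and so is $f(\emptyset)$.
\end{proof}

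\subsection{The non-vanishing theorem}

\begin{theorem}\label{thm:nonvan}
There are a non-empty set $Q$ of special primes of level $M+1$, avoiding any given finite set, and a cyclic extension $L/K$ of degree $n$ inside $K[Q]$, such that
\begin{enumerate}[label=(\roman*)]
\item the primes in $Q$ are totally ramified in $L/K$, and those in $\Sigma$ split completely;
\item $\cS(Q)=\langle\bar c\rangle$, and $\loc_\ell c=0$ for all $\ell\in Q$;
\item every non-trivial character of $\Gal(L/K)$ occurs in $E(L)\otimes\Q(\zeta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Define $h$ by $\pi^h\cO=p^M\cO$, and apply Proposition \ref{prop:blocks} with $d=2h-1$. Let $Q^*$ be the union of all $d$ blocks. With $\psi_\ell$ as in Lemma \ref{lem:char}, define characters of $\cG_{Q^*}$ by
\[
\chi_i=\prod_{\ell\in B_i}\zeta^{\psi_\ell},\qquad\chi_I=\prod_{i\in I}\chi_i.
\]
For $0\leq j<k$, the character $\chi_I^{p^j}$ is admissible at level $M$ and is ramified exactly at $Q_I$.

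Since $d$ is odd, $Q^*$ is a core set. Proposition \ref{prop:rigid}, applied at level $\mu$ to the trivial character, shows that $Z_1(Q^*)$ is not divisible by $p^\mu$. So there is a homomorphism $\lambda:E(K[Q^*])\to\Z_{(p)}$ with $\ord_p\lambda(Z_1(Q^*))<\mu$. Extend it $\cO$-linearly.

Fix the set $T$ used to define $Z_\chi(Q^*)$. The definition then has the form $Z_\chi(Q^*)=\sum_g\chi(g)P_g$, where $g$ runs over $\cG_{Q^*}$ and the points $P_g$ do not depend on $\chi$. Hence
\[
f(I)=\prod_{j=0}^{k-1}\lambda\Bigl(Z_{\chi_I^{p^j}}(Q^*)\Bigr)
\]
has the shape required in Lemma \ref{lem:cube}. We have $\ord_pf(\emptyset)<k\mu=M$. So there is a set $I$ of odd size for which $f(I)$ is not divisible by $p^M$.

Let $\chi=\chi_I^{p^j}$ with $0\leq j<k$. Then $Z_\chi(Q^*)$ is not divisible by $p^M$, so $\kappa_\chi(Q^*)\neq0$ at level $M$. The set $Q_\chi=Q_I$ is a core set. Therefore $\kappa_\chi(Q_I)\neq0$ by Proposition \ref{prop:rigid}, and $y_\chi\neq0$ by Proposition \ref{prop:classes}(iii).

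Take $Q=Q_I$, and let $L$ be the field cut out by $\chi_I$. Then (i) and (ii) hold by construction. The elements $y_\chi$ show that $E(L)\otimes\Q(\zeta)$ contains a character of each order $p,p^2,\dots,p^k$. Characters of the same order are Galois conjugate, so (iii) holds.
\end{proof}

\section{Capitulation over dihedral fields}\label{sec:cap}

\subsection{The kernel of the trace}

\begin{proposition}\label{prop:cap}
For $c$ and $L$ as in Theorem \ref{thm:nonvan}, the image of $c$ in $H^1(L,E)$ is zero.
\end{proposition}

\begin{proof}
Let $\sigma$ generate $G=\Gal(L/K)$, and put $t=\sigma-1$. Let $A$ be the kernel of the trace $\Res_{L/K}E\to E$. Its geometric points are the tuples $(P_g)_{g\in G}$ with sum zero. The group $G$ acts by translating the indices. An element of $G_K$ acts on each coordinate, and also translates the indices through its image in $G$.

The ring $R=\Z_p[G]/(1+\sigma+\dots+\sigma^{n-1})$ acts on $A[p^\infty]$. It is local, with maximal ideal $\mathfrak m=(p,t)$, and is free of rank $n-1$ over $\Z_p$. Its defining relation reads $n(1+\frac{n-1}2t)\in t^2R$, so $n\in t^2R$. The endomorphism $t$ of $A$ is an isogeny, whose kernel is the diagonal copy of $E[n]$. By Lemma \ref{lem:image}(i) we have $A(K)[p]=0$, and so
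\[
H^1(K,E[n])=H^1(K,A[p^\infty])[t],\qquad H^1(K,E[p])=H^1(K,A[p^\infty])[\mathfrak m].
\]
Let $Y$ be the $p^\infty$-Selmer group of $A/K$. We claim that
\begin{equation}\label{eq:claim}
c\in Y\qquad\text{and}\qquad Y[\mathfrak m]\subset\cS(Q).
\end{equation}
Both assertions are local.

Let $v\in\Sigma$. It splits completely in $L$, so $A\cong E^{n-1}$ over $K_v$, with $E[n]$ embedded diagonally. A class in $H^1(K_v,E[n])$ thus dies in $H^1(K_v,A)$ if and only if it dies in $H^1(K_v,E)$.

At a prime $v$ outside $Q\cup\Sigma$, both $A$ and $E$ have good reduction and $v\nmid p$. A class in $H^1(K_v,E[n])$ dies in $H^1(K_v,A)$ if and only if it is unramified, and the same holds for $E$.

Let $\ell\in Q$. The class $c$ is trivial at $\ell$. Suppose that $x\in\Hom(G_{K_\ell},E[p])$ dies in $H^1(K_\ell,A)$. As $\ell\neq p$, we have $A(K_\ell)\otimes\Q_p/\Z_p=0$, so $x(g)=gP-P$ for some $P\in A[p^\infty]$. The point $tP$ is fixed by $G_{K_\ell}$. Inertia acts trivially on $E[p^\infty]$ and maps onto $G$, so $t^2P=0$. Hence $P\in A[n]$. All of $A[n]$ is defined over $K'_\ell$, since that field contains $L$ and the coordinates of $E[n]$. So $x$ is transverse. This proves \eqref{eq:claim}.

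Since $\dim\cS(Q)=1$, Nakayama's lemma shows that the Pontryagin dual $Y^\vee$ is a cyclic $R$-module. We obtain surjections
\[
R\longrightarrow Y^\vee\longrightarrow\bigl(A(K)\otimes\Q_p/\Z_p\bigr)^\vee.
\]
The group $A(K)$ consists of the points of trace zero in $E(L)$. By Theorem \ref{thm:nonvan}(iii) it has rank at least $n-1$. So both maps are isomorphisms, and $Y=A(K)\otimes\Q_p/\Z_p$. Therefore $c$ dies in $H^1(K,A)$, and hence in $H^1(K,\Res_{L/K}E)=H^1(L,E)$. Under Shapiro's isomorphism the diagonal embedding of $E$ induces the restriction map, so this is the assertion of the proposition.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and its corollaries}\label{sec:proofs}
From now on $n$ need not be a prime power.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:known} there is a Heegner field $K$ with $\mu_p$ finite for all $p\mid n$. In case (b), any imaginary quadratic field in which the primes dividing $2Nn$ split will do.

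For each prime power $p^k$ exactly dividing $n$, lift the $p$-primary part of the given element to $\Sel^{(p^k)}(E/\Q)$. The lift has order $p^k$. Theorem \ref{thm:nonvan} and Proposition \ref{prop:cap} give a cyclic extension of $K$ of degree $p^k$, inside a ring class field, over which that part capitulates.

The compositum $L$ of these extensions is cyclic of degree $n$ over $K$, and the element capitulates over $L$. As $\tau$ acts on $\Gal(L/K)$ by inversion, the fixed field $F$ of $\tau$ in $L$ is dihedral of degree $n$. Since $[L:F]=2$ and $n$ is odd, the element already capitulates over $F$. The primes that ramify in $L/K$ can be taken outside any finite set, so we obtain infinitely many fields.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:solv}]
Write $n=2^a3^bn'$, with $n'$ prime to $6$. By Theorem \ref{thm:main}, the part of order $n'$ capitulates over a dihedral field of degree $n'$, or is trivial. Let $q$ be $2$ or $3$. By Cassels' theorem \cite{Cas}, over any number field an element of order $q$ in $\Sha$ capitulates over an extension of degree $q$. By induction, an element of order $q^j$ capitulates over a tower of at most $j$ such extensions, and this tower has solvable Galois closure. The compositum of the three fields has solvable Galois closure and degree at most $n$. The element capitulates over it, so its degree is also a multiple of $n$.
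\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pit}]
Take $K$ as in the proof of Theorem \ref{thm:main}. Write $S$ as a direct sum of cyclic groups of prime power order. Apply Theorem \ref{thm:nonvan} and Proposition \ref{prop:cap} to a generator of each, with disjoint sets $Q$. Each resulting extension of $K$ is totally ramified at a prime where the others are unramified. So their compositum has group $S$ over $K$, and we take $F$ to be its subfield fixed by $\tau$.
\end{proof}

\section{Bounding the discriminant}\label{sec:bound}

Every prime in our construction was chosen by the Chebotarev theorem, so we need only an effective form of that theorem.

\begin{lemma}\label{lem:least}
Assume \textup{(Z)}. Let $\Omega/\Q$ be a Galois extension of degree $m$, and let $b\geq16$ be an integer divisible by all primes that ramify in $\Omega$. Every conjugacy class $\mathcal C$ of $\Gal(\Omega/\Q)$ is the Frobenius class of a prime $\ell\nmid b$ with
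\[
\log\ell\ll\log m+\log\log b.
\]
\end{lemma}

\begin{proof}
Let $\psi_{\mathcal C}$ be the Chebyshev function of $\mathcal C$. By (Z) and the functional equation, the non-trivial zeros of $\zeta_\Omega$ have real part between $1-\theta$ and $\theta$. The explicit formula of Lagarias and Odlyzko \cite[Theorem 7.1]{LO}, estimated as in \cite[\S9]{LO} with $x^\theta$ in place of $x^{1/2}$, gives
\[
\psi_{\mathcal C}(x)=\frac{|\mathcal C|}{m}\,x+O\bigl(x^\theta\log x\,(\log|\disc\Omega|+m\log x)\bigr).
\]
An effective Chebotarev theorem under (Z) is also proved in \cite{FSW}. By \cite[Proposition 6]{Se2} we have $\log|\disc\Omega|\leq m\log(mb)$. Higher prime powers and primes dividing $b$ contribute $O(x^{1/2}+\log b)$. So the main term dominates once $x$ exceeds a fixed power of $2m\log b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
All implied constants depend only on $n$ and $\theta$. The root discriminant of a compositum is at most the product of the root discriminants, so we may assume that $n=p^k$. Put
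\[
\Lambda=\mu r+\omega(N)+\log|D|+\log\log N.
\]
In the proof of Theorem \ref{thm:nonvan} we have $M=k\mu$ and $d\ll\mu$. So the total number of primes chosen, including those in $B_0$, is $(d+1)s\ll\mu r$.

Each of them is required to have a given Frobenius class in one of the fields $\Omega_X$ of Lemma \ref{lem:cheb}. The group $X$ is generated by $c$ and $O(\mu r)$ classes of order $p$. We have $|U|\leq n^{|\Sigma|}h_K$, where the class number $h_K$ is at most $|D|$ and $|\Sigma|\leq2\omega(N)+2$. Since
\[
[\Omega_X:\Q]\leq2\,p^{4(M+1)}\,|U|\,|X|^2,
\]
it follows that $\log[\Omega_X:\Q]\ll\Lambda$. The field $\Omega_X$ is ramified only at primes dividing $b$, the product of $N|D|p$ and the primes already chosen.

Choose each prime by Lemma \ref{lem:least}. Suppose that the earlier ones satisfy $\log\ell\leq C\Lambda$, where $C\geq1$. Then $\log\log b\ll\Lambda+\log C$, so the next one satisfies $\log\ell\ll\Lambda+\log C$. If $C$ is large enough in terms of $n$ and $\theta$, this is again at most $C\Lambda$. By induction, $\log\ell\ll\Lambda$ for all the primes.

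The extension $L/K$ is tamely ramified, and ramified only at the primes in $Q$. Hence
\[
|\disc F|^2\leq|\disc L|=|D|^n\prod_{\ell\in Q}\ell^{2(n-1)},
\]
and $\log|\disc F|\ll\mu r\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:five}]
The number of curves with $H_E\leq x$ is $\asymp x^{10}$. Put $z=\log\log x$. We discard $o(x^{10})$ curves at each of several steps.

First discard the curves with $H_E\leq x^{1/2}$, and those for which $G_\Q\to\mathrm{Aut}\,E[5]$ is not onto \cite{Du}. A prime $q\leq x$ divides the discriminant of a proportion $O(1/q)$ of the curves, and each discriminant has $O(1)$ larger prime factors. So the mean of $\omega(N)$ is $O(z)$, and we may assume that $\omega(N)\leq z^2$.

Apply Lemma \ref{lem:least} to complex conjugation in the field generated by $\sqrt{-1}$ and the square roots of the primes dividing $10N$. This gives a prime $q\equiv7\pmod8$ such that every prime dividing $10N$ splits in $K=\Q(\sqrt{-q})$. We have $q\leq y$, where $y=\exp(Cz^2)$ for a constant $C$. Every Tamagawa number of $E$ is $O(\log x)$, so Theorem \ref{thm:known}(iii) gives $\mu_5\ll z^3$.

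The quadratic twist of $E$ by an integer of absolute value at most $y$ has height $O(xy^{1/2})$, and each curve arises in this way from $O(y)$ curves $E$. By the theorem of Bhargava and Shankar \cite{BS} that the $5$-Selmer group has average size $6$, the sum of $|\Sel^{(5)}|$ over the curves of height $O(xy^{1/2})$ is $O(x^{10}y^5)$. So only $O(x^{10}/y)$ curves $E$ have such a twist, possibly the trivial one, with $|\Sel^{(5)}|>y^7$. Discard these. The group $\Sel^{(5)}(E/K)$ is the direct sum of the $5$-Selmer groups of $E$ and of its twist by $-q$, so for the remaining curves $r\ll z^2$.

Thus $\mu r\ll z^5$, and Theorem \ref{thm:bound} gives $\log|\disc F|\ll z^{10}$.
\end{proof}

\end{document}
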